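\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\AA{{\mathbb A}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf The Order of the Jet Scheme that Detects}

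{\bf Rational Singularities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic
zero, and let $X_m$ be the scheme of morphisms $\Spec k[t]/(t^{m+1})\to X$.
Musta\c{t}\u{a} \cite{Mu} proved that a locally complete intersection (l.c.i.)
variety has rational singularities if and only if all of the infinitely many
schemes $X_m$ are irreducible. We determine, up to a constant in the exponent,
how far in this tower one has to go.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $X$ is an
l.c.i.\ variety of dimension $n$ and $m$ is any one integer with
$m\geq 2^{C2^n}$, then $X$ has rational singularities if and only if $X_m$ is
irreducible.

On the other hand, for every $n\geq 2$ there is an $n$-dimensional hypersurface
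$X$ with a non-rational singularity such that $X_m$ is irreducible for all
$m<2^{2^{n-1}}$.
\end{theorem}

Thus, if $m(n)$ is the least order that works for all l.c.i.\ varieties of
dimension $n\geq 2$, then
$$\tfrac12\cdot 2^n\ \leq\ \log_2 m(n)\ \leq\ C\cdot 2^n.$$
The constant is effectively computable. The upper bound comes from a statement
which needs no l.c.i.\ hypothesis.

\begin{theorem}\label{general}
Let $X$ be any variety of dimension $n$, and let $M=2^{C2^n}$.
\begin{enumerate}
\item[i)] If $X_m$ is irreducible for all $m\leq M$, then $X$ is normal and has
rational singularities.
\item[ii)] If $\dim X_m=(m+1)n$ for all $m\leq M$, then this holds for all $m$.
\end{enumerate}
\end{theorem}

By \cite{EM} and \cite[Proposition 1.6]{Mu}, part ii) implies that a normal
l.c.i.\ variety is log canonical as soon as one $X_m$ with $m\geq M$ is pure
dimensional.

\smallskip

These results should be compared with the following earlier ones. It is noted in
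\cite[\S4]{Mu} that $X_1$ suffices for curves and $X_5$ for surfaces.
Musta\c{t}\u{a} and Nakamura \cite[\S3]{MN} showed that the log canonicity of a
pair with smooth ambient space is decided by a number of jet schemes that depends
only on the dimension and the exponent. The mere existence of a bound in
Theorem~\ref{general} is a case of the finite determination conjecture of Ishii
\cite{Is}. The usual tool for such statements is the method of generic limits
\cite{dFEM}, which gives no value for the bound. With $M=\infty$,
Theorem~\ref{general}\,i) is due to de Fernex and Docampo \cite{dFD} and to Ein,
Ishii and Musta\c{t}\u{a} \cite{EIM}. What is new here is an effective bound, with
the right order of growth in the dimension of $X$.

We do not obtain the exact value of $m(n)$. In the last section we conjecture a
formula for it in terms of Sylvester's sequence and prove the corresponding lower
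bound. We prove the matching upper bound only for hypersurfaces whose
non-rationality is detected by weights.

\smallskip

The upper bounds follow from a result on valuations. We write $A(E)$ for the log
discrepancy of a prime divisor $E$ over a smooth variety.

\begin{theorem}\label{valuative}
Let $\fa$ be a nonzero ideal on a smooth complex variety of dimension $N$, and let
$1\leq r\leq N$ be an integer. If a divisor $E$ satisfies $A(E)\leq r\ord_E\fa$,
then there is a divisor $E'$ with the same center such that
$$A(E')\leq r\ord_{E'}\fa\qquad\text{and}\qquad\log_2A(E')=O(2^{N-r}+N^5).$$
The same holds with strict inequality for both $E$ and $E'$.
\end{theorem}

Here and below, all implied constants are absolute.

The proof goes as follows. We enlarge $\fa$ as much as possible and choose a
valuation $v$ which computes its log canonical threshold, with $v(\fa)=1$. The
orders of differential forms along $v$ give numbers $e_1\leq\dots\leq e_N$, which
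take the place of the weights of a monomial valuation. A Frobenius splitting
argument shows that the valuation ideals of $v$ have colengths not much larger than
in the monomial case. From this we get a divisor $E'$ with $A(E')$ at most about
$1/\prod e_l$.

It remains to bound $\prod e_l$ from below. Suppose that $e_1,\dots,e_k$ are much
smaller than $e_{k+1}$. We treat the first $k$ coordinates as constants, and find a
rational number $c$ slightly less than $1$ such that $\exp(2\pi\sqrt{-1}\,c)$ is a
monodromy eigenvalue. Its denominator is then bounded in terms of a Milnor number,
hence in terms of the larger $e_l$. The resulting inequality is modelled on the
product--sum inequalities for lattice simplices with one interior lattice point, due
to Hensley \cite{He}, Lagarias and Ziegler \cite{LZ}, and Pikhurko \cite{Pi}. As in
their work, iterating it gives a doubly exponential bound.

The first section collects the facts we need on jets and valuations. The second
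contains the colength estimate and the construction of $E'$. The monodromy argument
is in the third section. The fourth proves the product--sum inequality and the upper
bounds, and the fifth deals with sharpness.

\section{Jets and Valuations}

By the Lefschetz principle, we may and will work over $\CC$. Unless stated
otherwise, a \emph{valuation} is a positive rational multiple of some $\ord_E$, and
$A$ is extended to valuations by homogeneity.

Let $\pi_m:X_m\to X$ be the projection. The closure of $\pi_m^{-1}(X_{\rm reg})$ is
a component of $X_m$ of dimension $(m+1)n$. Hence $X_m$ is reducible whenever
\begin{equation}\label{crit}
\dim\pi_m^{-1}(X_{\rm sing})\geq (m+1)n.
\end{equation}
If $X$ is l.c.i., then the converse holds, and the reducibility of $X_m$ implies
that of $X_{m+1}$ \cite[Propositions 1.4 and 1.6]{Mu}.

We use the following results of \cite{ELM} on the arc space of a smooth variety $Y$.
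The order along the general arc of an irreducible closed cylinder $Z$ not dominating
$Y$ is an integer-valued valuation $w$, and $A(w)\leq\operatorname{codim}Z$.
Conversely, every $\ord_E$ arises from an irreducible closed cylinder $Z_E$ of
codimension exactly $A(E)$.

\smallskip

Let $K$ be a function field of dimension $N$, and $v$ a valuation with ring $\cO_v$.
The forms $\dlog g$, for $g\in K^*$, span a free $\cO_v$-module $M_v$ of rank $N$.
It is the stalk of $\Omega^1(\log E)$ at the generic point of the divisor $E$ of
$v$. For a $p$-form $\alpha$, put
$$v(\alpha)=\max\{v(g)\mid\alpha\in g\textstyle\bigwedge^pM_v\}.$$
This is the K\"ahler seminorm of Temkin \cite{Te}. We write $\ini(\cdot)$ for initial
forms with respect to $v$, of functions and of differential forms. The following
properties are standard in characteristic zero.
\begin{itemize}
\item The value $v(\alpha)$ does not change when $v$ is extended to a finite
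extension of $K$.
\item We have $v(dg_1\wedge\dots\wedge dg_p)\geq\sum v(g_i)$, with equality if and
only if the $\ini(g_i)$ are algebraically independent over $\CC$.
\item If $v$ is centered on a smooth model with local volume form $\omega$, then its
log discrepancy over that model is $v(\omega)$.
\end{itemize}

All our regular local rings are essentially of finite type over $\CC$. A \emph{pair}
on such a ring is a formal product $\Delta$ of nonzero ideals with rational
exponents, possibly negative. It is \emph{lc} if $A(w)\geq w(\Delta)$ for all
valuations $w$ centered on the spectrum. The $w$ giving equality are its
\emph{lc places}. They are monomial on any log resolution, so there are only
countably many of them.

Let $\cO\subseteq\cO'$ be regular local rings, with a finite extension of fraction
fields, and let $J\in\cO'$ be the Jacobian. If $\Delta$ is lc on $\cO$, then
$\Delta\cdot J^{-1}$ is lc on $\cO'$. Its lc places are the valuations centered on
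$\Spec\cO'$ which extend lc places of $\Delta$.

If $v$ dominates a regular local ring $\cO'$, we put
$$\fa_T=\{g\in\cO'\mid v(g)\geq T\},\qquad \ell(T)=\length(\cO'/\fa_T).$$
The domain $\gr_v\cO'$ has transcendence degree $D=\dim\cO'$ over the residue field
$\kappa$ of $\cO'$. Its \emph{successive minima} $b_1\leq\dots\leq b_D$ are defined
as follows: $b_i$ is the least $T$ such that there are $i$ homogeneous elements of
degree $\leq T$ which are algebraically independent over $\kappa$. We set
$b_{D+1}=\infty$. For an ideal $\fb$ of finite colength, the Hilbert--Samuel
multiplicity satisfies
\begin{equation}\label{lech}
\length(\cO'/\fb)\leq\mult(\fb)\leq D!\,\length(\cO'/\fb),
\end{equation}
the second inequality being due to Lech \cite{Le}.

\smallskip

From now on, $(\cO,\fm)$ is the local ring of $Y=\AA^N$ at the origin, $K$ is its
fraction field, and $dy=dy_1\wedge\dots\wedge dy_N$. A \emph{Koll\'ar component} is
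(the valuation of) a divisor $E$ over the origin which is the only exceptional
divisor of a projective birational morphism $Y_E\to Y$, with $-E$ relatively ample
and $(Y_E,E)$ plt. If a product of $\fm$-primary ideals with positive exponents is lc
but not klt, then one of its lc places is a Koll\'ar component. For a Koll\'ar
component $v$, the ring $R=\gr_v\cO$ is finitely generated, and $\Spec R$ is the
orbifold cone over $(E,{\rm Diff}_E)$, which is klt. For these facts, see \cite{Xu}
and \cite{LX}.

\begin{lemma}\label{kollar}
Let $v$ be a Koll\'ar component and $R=\gr_v\cO$.
\begin{enumerate}
\item[i)] The form $\ini(dy)$ generates the canonical module of $R$.
\item[ii)] For sufficiently divisible $T$, the pair $\fa_T^{A(v)/T}$ is lc, and its
only lc places are the multiples of $v$.
\item[iii)] Let $F\in\cO$. If $v$ is an lc place of an lc pair $(F)\cdot\Delta$,
where $\Delta$ has positive exponents, then $(\Spec R,{\rm div}\ini(F))$ is lc.
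\end{enumerate}
\end{lemma}

\begin{proof}
We may take $v=\ord_E$. The spectrum of the extended Rees algebra
$\bigoplus_{T\in\ZZ}\fa_Tt^{-T}$ is normal, and $\Spec R$ is its divisor $t=0$. The
form $t^{-A(E)}dy\wedge dt$ has no zeros or poles on it, and the residue of its
quotient by $t$ is $\ini(dy)$. This gives i).

The crepant pullback to $Y_E$ of the pair in ii) is the plt pair $(Y_E,E)$.

In iii), let $\widetilde F$ be the strict transform of ${\rm div}\,F$. By adjunction,
$(E,{\rm Diff}_E+\widetilde F|_E)$ is lc, and its anti-log canonical class is a
nonnegative multiple of $-E|_E$. Hence the cone over it is lc.
\end{proof}

\section{Colengths of Valuation Ideals via Frobenius Splitting}

In this section $v$ is a Koll\'ar component and $R=\gr_v\cO$. We fix the following
data:
\begin{itemize}
\item a regular local ring $\cO'\supseteq\cO$ of dimension $D$, whose fraction field
is finite over $K$, and an extension of $v$ dominating it;
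\item an element $F\in\cO$ such that $(\Spec R,{\rm div}\ini(F))$ is lc;
\item an element $\varpi\in\cO'$ such that $F$ and the Jacobian $J$ of $\cO'$ over
$\cO$ are powers of $\varpi$, up to units of $\cO'$.
\end{itemize}
The basic case is $\cO'=\cO$ and $F=\varpi=1$. The general case is needed in
Section~4, where it matters that the constant below depends only on $D$.

\begin{proposition}\label{growth}
There is a constant $\Gamma_D=2^{O(D^2)}$ such that the colength function and the
successive minima of $v$ on $\cO'$ satisfy
$$\ell(T)\leq\Gamma_D\,(T/S)^i\,\ell(S)$$
whenever $1\leq i\leq D$, $\,b_i\leq S\leq T\leq b_{i+1}$, and $S\geq v(\varpi J/F)$.
\end{proposition}

\begin{proof}
We may assume $S<T$. Let $R'=\gr_v\cO'$ and $V=R'_{<T}$, so that
$\dim_\kappa V=\ell(T)$. Choose homogeneous $x_1,\dots,x_i\in V$ of degree $\leq S$
which are algebraically independent over $\kappa$. Choose also a transcendence basis
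$u_1,\dots,u_h$ of $\kappa$ over $\CC$. The field $L=\kappa(V)$ is finite over
$\CC(u,x)$. Write $F$ as a unit times $\varpi^a$, and fix a rational number $0<t<1$
with $ta\geq a-1$. The pair $(\Spec R,\,t\,{\rm div}\ini(F))$ is klt.

We spread out these data, including a smooth model on which $v$ is given by a
divisor, over a finitely generated $\ZZ$-algebra. We then pass to a general geometric
closed fiber, of characteristic $p$, and keep the notation. This preserves $\ell(T)$
and $\ell((i+2)S)$, and the finite field extensions above stay separable. In
particular, $(u,x)$ is a $p$-basis of $L$.

By \cite{HY}, the general reduction of a klt pair is strongly $F$-regular. So for
infinitely many powers $q$ of $p$ there is a $q^{-1}$-linear map $R\to R$ which takes
$\ini(F)^{\lceil tq\rceil}$ to $1$. Let $\mathcal C$ be the corresponding iterate of
the Cartier operator on top forms, and let $\omega=\ini(dy)$. By
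Lemma~\ref{kollar}\,i) and duality, there is $\sigma\in R$ such that
$$\psi(g)=\mathcal C\big(\sigma\ini(F)^{\lceil tq\rceil}g\,\omega\big)/\omega$$
satisfies $\psi(1)=1$. We may take $\sigma$ homogeneous, and then $\psi$ divides
degrees by $q$. The same formula extends $\psi$ to the fraction field of $R'$.

We claim that
\begin{equation}\label{shift}
\ini(\varpi J/F)\,\psi(R')\subseteq R'.
\end{equation}
Indeed, let $\omega'=dy/J$, a volume form of $\cO'$. For homogeneous $g\in R'$, our
choice of $t$ shows that the argument of $\mathcal C$ is the initial form of some
$\alpha\in(F/\varpi)^q\cO'\omega'$. Therefore
$\mathcal C(\alpha)\in(F/\varpi)\cO'\omega'$. Expanding $\alpha$ in powers of a
uniformizer of $v$, we see that $\mathcal C(\ini\alpha)$ is either zero or equal to
$\ini\mathcal C(\alpha)$. This proves (\ref{shift}).

Let $s=\lfloor qS/T\rfloor$, and let $V^s\subseteq R'_{<qS}$ be the span of the
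products of $s$ elements of $V$. Let $\mu$ run over the $q^{h+i}$ monomials in
$(u,x)$ with all exponents less than $q$. By (\ref{shift}), each map
$$g\longmapsto\ini(\varpi J/F)\,\psi(\mu g)$$
sends $V^s$ into $R'_{<(i+2)S}$. These maps have no common kernel. Indeed, the $\mu$
span $L$ over $L^q$, so an element $g$ of the common kernel satisfies $\psi(Lg)=0$,
while $\psi(1)=1$. Since $[\kappa:\kappa^q]=q^h$, we get
$$\dim_\kappa V^s\leq q^i\,\ell((i+2)S).$$

The spaces $V^s$ form the homogeneous coordinate ring of a nondegenerate,
geometrically reduced $\kappa$-variety $Z\subseteq\PP(V)$ of dimension $i$. Letting
$q\to\infty$ gives
$$\deg Z\leq i!\,(T/S)^i\,\ell((i+2)S).$$
The affine cone over a geometric component of degree $d$ spans a space of dimension
at most $d+i$. Hence $\ell(T)\leq(i+1)\deg Z$.

Finally, back in characteristic zero, the inclusion
$\fa_S^{D+2}\subseteq\fa_{(i+2)S}$ and (\ref{lech}) give
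$\ell((i+2)S)\leq D!\,(D+2)^D\ell(S)$.
\end{proof}

In the rest of this section we take $\cO'=\cO$.

\begin{corollary}\label{minima}
We have $\ell(T)\leq\Gamma_N^N\prod_i(T/b_i)$ for all $T\geq b_N$. Moreover,
$b_N\leq 2^{O(N^3)}A(v)$.
\end{corollary}

\begin{proof}
Since $\ell(b_1)=1$, the first assertion follows by applying
Proposition~\ref{growth} on consecutive intervals.

Put $A=A(v)$, and let $t$ be a positive integer with $2tA\leq b_N$. As $b_1\leq A$,
we get in the same way $\ell(2tA)\leq\Gamma_N^N(2t)^{N-1}\ell(A)$. On the other hand,
as in \cite{ELS}, the subadditivity of multiplier ideals gives
$$\fa_{2tA}\subseteq\mathcal J(\fa_{2tA})\subseteq
\mathcal J(\fa_{2tA}^{1/t})^t\subseteq\fa_A^t.$$
By (\ref{lech}), $\ell(2tA)\geq t^N\ell(A)/N!$. Therefore $t\leq 2^{O(N^3)}$.
\end{proof}

The divisor of $v$ itself may have very large log discrepancy. We now replace it by a
vertex of a suitable polyhedral set.

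\begin{proposition}\label{index}
Let $\fa=\{g\in\cO\mid v(g)\geq1\}$, and suppose that $v(\fa)=1$ and
$A(v)=\lct(\fa)$. Then some divisor $E$ computing $\lct(\fa)$ satisfies
$$\ord_E\fa\leq 2^{O(N^5)}\big/\textstyle\prod_ib_i.$$
\end{proposition}

\begin{proof}
Choose $x_1,\dots,x_N\in\cO$ with $v(x_i)=b_i$ and with algebraically independent
initial forms. Write $dx_1\wedge\dots\wedge dx_N=H\,dy$. Let
$\beta_i\in[b_i,2b_i]$ be an integral power of $2$, and let $B=1+\sum\beta_i$. Since
$A(v)\leq N$, Corollary~\ref{minima} and (\ref{lech}) give
$$B\leq 2^{O(N^3)},\qquad\mult(\fa)\leq C_1/\textstyle\prod\beta_i,\quad
\text{with } C_1=2^{O(N^4)}.$$

Fix generators $f_1,f_2,\dots$ of $\fa$, and a log resolution $W$ of $\fa$, $H$, the
$x_i$ and the $f_j$. Let $\Sigma$ be the set of real monomial valuations $w$ on $W$
such that
$$w(\fa)=1,\qquad A(w)=\lct(\fa)=\sum w(x_i)-w(H),\qquad w(x_i)\leq\beta_i.$$
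This is a finite union of compact rational polytopes, and it contains $v$. The
function $\sum w(x_i)^2$ attains its maximum on $\Sigma$ at a vertex $w$ of one of
these polytopes. Thus $w=\ord_E/\ord_E\fa$ for a divisor $E$ computing $\lct(\fa)$.
After toroidal blow-ups, we may assume that $E$ lies on $W$.

From now on, initial forms are taken with respect to $w$. The equality
$A(w)=\sum w(x_i)-w(H)$ says that the $\ini(x_i)$ are algebraically independent. Let
$G$ consist of $H$ and of those $f_j$ with $w(f_j)=1$. For $g\in G$, let
$P_g(X_1,\dots,X_N,Z)$ be the irreducible relation between the $\ini(x_i)$ and
$\ini(g)$. It is homogeneous for the weights given by $w$, and at least two different
powers of $Z$ occur in it.

We bound its degrees. For an integer $T>0$, the part of $\gr_w\cO$ of degree $<T$ has
dimension at most $\length(\cO/\fa^T)\leq T^N\mult(\fa)$. It contains the monomials
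$\ini(x)^u\ini(g)^l$ with $\sum u_i\beta_i+lB<T$, and there are at least
$T^{N+1}/((N+1)!\,B\prod\beta_i)$ of these. They are therefore linearly dependent for
some $T=2^{O(N^4)}$ with $T\geq B$. It follows that
$$\deg_{X_i}P_g\leq T/\beta_i,\qquad\deg_ZP_g\leq T.$$

Consider the following linear system in the unknowns $\xi_1,\dots,\xi_N,\xi_H$, where
we put $\xi_g=1$ for the other elements $g$ of $G$:
\begin{itemize}
\item each $P_g$ is homogeneous for the weights $(\xi_1,\dots,\xi_N,\xi_g)$;
\item $\xi_i=\beta_i$ for each $i$ with $w(x_i)=\beta_i$.
\end{itemize}
The values of $w$ give a solution. We claim that it is the only one.

Otherwise, the associated homogeneous system, in which $\xi_g=0$ for the $f_j$ in
$G$, has a nonzero integral solution $\xi$. As $\xi_H$ is determined by the $\xi_i$,
some $\xi_i$ is nonzero. Extend the monomial valuation of $\CC(\ini x)$ with weights
$\xi_i$ to a valuation $\nu$ of the fraction field of $\gr_w\cO$. The homogeneity of
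$P_g$ forces $\nu(\ini g)=\xi_g$ for all $g\in G$.

This fraction field is the function field of the $\PP^1$-bundle compactifying the
normal bundle of $E$. The zero and infinity sections, together with the inverse
images of the other boundary components of $W$, form a normal crossing divisor on it.
This divisor supports the divisor of the logarithmic form $\bigwedge\dlog\ini(x_i)$.
Since $\nu$ takes the value $0$ on this form, it is monomial with respect to its polar
components. So $\nu$ is given by a weight of arbitrary sign on $E$, and by positive
weights on some polar components of $\bigwedge\dlog x_i$ which meet $E$.

For small $t>0$, adding $t$ times these weights to that of $w$ gives a monomial
valuation $w_t$ on $W$. It satisfies $A(w_t)=\sum w_t(x_i)-w_t(H)$ and
$$w_t(g)=w(g)+t\,\nu(\ini g)\qquad\text{for } g=x_i,\ H,\ f_j.$$
In particular, $w_t(\fa)=1$ and $w_t(x_i)\leq\beta_i$. Starting from $-\xi$, we get in
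the same way a valuation $w_{-t}$. The numbers $A(w_{\pm t})$ are both at least
$\lct(\fa)$, and their average is $\lct(\fa)$. Hence $w_{\pm t}\in\Sigma$. By strict
convexity this contradicts the choice of $w$, and the claim is proved.

Choose $N+1$ independent equations of the system. They have integer coefficients and
integer right-hand sides, once we multiply $\xi_i=\beta_i$ by $1/\beta_i$ when
$\beta_i<1$. The coefficients of $\xi_i$ are at most $T/\beta_i$ in absolute value, and
those of $\xi_H$ are at most $T$. By Cramer's rule, the $w(x_i)$ have a common
denominator which is at most $(N+1)!\,T^{N+1}/\prod\beta_i$.

Finally, the index of $\sum\ZZ\,w(x_i)$ in the value group $(\ord_E\fa)^{-1}\ZZ$ is at
most the rank $\rho$ of $\gr_w\cO$ over $\CC[\ini x]$. Comparing the growth of Hilbert
functions gives $\rho/\prod w(x_i)\leq\mult(\fa)$. Thus $\rho\leq C_1$, and the
proposition follows.
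\end{proof}

\section{Bounding Denominators via Monodromy}

The link between discrepancies, asymptotics of periods and eigenvalues of monodromy
goes back to Malgrange and Varchenko (see \cite{AGV}). We need a version in which the
boundary may contain a negative multiple of a smooth divisor. We denote Euler's
function by $\varphi$.

\begin{proposition}\label{monodromy}
Let $\cO'$ be a regular local ring of dimension $d+1\geq2$, let $\varpi$ be part of a
regular system of parameters, let $\fb$ be a proper ideal of finite colength, and let
$v$ be a valuation dominating $\cO'$. Suppose that:
\begin{enumerate}
\item[i)] $v$ is an lc place of an lc pair $\fb^\lambda\varpi^\gamma$, with
$0<\lambda<1$;
\item[ii)] $v$ is an lc place of an lc pair $\Delta_*=\fc^{u}\varpi^{\gamma_*}$, with
$u>0$, which has finitely many lc places up to scaling.
\end{enumerate}
Put $t_0=(A_{\cO'}(v)-v(\varpi))/v(\fb)$. Then there is a rational number
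$c\in[t_0,\lambda]$ whose denominator $q$ satisfies
$$\varphi(q)\leq 1+d!\,\length\big(\cO'/(\fb,\varpi)\big).$$
\end{proposition}

\begin{proof}
Choose a subfield of $\cO'$, purely transcendental over $\CC$, over which the residue
field is finite. Its algebraic closure is isomorphic to $\CC$. Extending scalars to it
changes neither log discrepancies nor colengths. So we may assume that $\cO'$ is the
local ring of a closed point $o$ on a smooth complex variety, with volume form
$\omega$. Let $W$ be a log resolution of $\fb\fc\varpi$ on which $v$ is given by a
boundary component $E$. Note that $E$ is projective and that $t_0>0$.

Let $\gamma(t)$ be the affine function such that $E$ has log discrepancy zero for
$\Delta_t=\fb^t\varpi^{\gamma(t)}$. It is decreasing, and $\gamma(t_0)=1$. Let $I$ be
the set of those $t$ for which all boundary components meeting $E$ have nonnegative
log discrepancy for $\Delta_t$. This is a closed interval containing $\lambda$.

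Suppose that $I$ contains some $t\in[0,t_0)$, which we may take rational. For small
rational $\epsilon>0$, the pair $\Delta_t^{1-\epsilon}\Delta_*^\epsilon$ is effective,
and the exponent of $\varpi$ in it exceeds $1$. For this pair $E$ has log discrepancy
zero. By ii), the other components meeting $E$ have positive log discrepancy. But the
strict transform of $\{\varpi=0\}$ has negative log discrepancy. This contradicts the
Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM}.

Therefore $c=\min I$ exists, is rational, and lies in $[t_0,\lambda]$. There is a
component $E_1$ meeting $E$ whose log discrepancy for $\Delta_t$ is a nonconstant
function of $t$ which vanishes at $c$.

\smallskip

Let $f$ be a general linear combination of generators of $\fb$. Denote restriction to
$\{\varpi=0\}$ by a bar. On a log resolution of $\bar\fb$, the form $d\bar f$ is a
local generator of $\bar\fb$ times a logarithmic form which vanishes nowhere over $o$.
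Hence $\bar\fb$ lies in the integral closure of the Jacobian ideal of $\bar f$ (this is
a case of Teissier's idealistic Bertini theorem). The Milnor number $\mu$ of $\bar f$
thus satisfies
$$\mu\leq\mult(\bar\fb)\leq d!\,\length\big(\cO'/(\fb,\varpi)\big).$$
The smooth local fibers of the map $(\varpi,f)$ are Milnor fibers of $\bar f$, so their
$(d-1)$st Betti number is at most $\mu+1$. Monodromy acts on integral homology. It is
therefore enough to find a loop of regular values whose monodromy on $H_{d-1}$ has the
eigenvalue $\exp(2\pi\sqrt{-1}\,c)$.

\smallskip

Let $Z$ be a component of $E\cap E_1$, with the other boundary components and the
strict transform of $\{f=0\}$ removed. Let $P\to Z$ be the principal
$(\CC^*)^2$-bundle given by the normal bundles of $E$ and $E_1$. The leading terms
$\varpi_0$, $f_0$, $\omega_0$ of $\varpi$, $f$, $\omega$ vanish nowhere on $P$. They
transform by characters $\chi_\varpi,\chi_f,\chi_\omega\in\ZZ^2$, where
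$\chi_\omega=(A(E),A(E_1))$. By the choice of $E_1$, the characters $\chi_\varpi$ and
$\chi_f$ are linearly independent, and
$$\chi_\omega=c\chi_f+\gamma(c)\chi_\varpi.$$

Thus $\widetilde Z=\{\varpi_0=f_0=1\}$ is a finite \'etale cover of $Z$. It carries
the nonzero top form $\alpha=\omega_0/(\dlog\varpi_0\wedge\dlog f_0)$. For divisible
$m$, the power $\alpha^{\otimes m}$ is, up to a constant, the pullback of the residue
along $Z$ of $\omega^{\otimes m}/(f^{cm}\varpi^{\gamma(c)m})$. This pluriform has at
worst logarithmic poles near $E$, because $c\in I$ and $c<1$. Hence $\alpha$ is a
logarithmic form. By a theorem of Deligne \cite[3.2.13--14]{De}, its cohomology class
is nonzero. Choose a cycle $\Gamma$ in $\widetilde Z$ with $\int_\Gamma\alpha\neq0$.

Let $\rho$ be a one-parameter subgroup of $(\CC^*)^2$ with
$\langle\chi_\varpi,\rho\rangle=0$ and $h=\langle\chi_f,\rho\rangle>0$. Then
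$hc=\langle\chi_\omega,\rho\rangle$ is an integer. The cycle $\rho(z)\Gamma$ lies in
$\{\varpi_0=1,\,f_0=z^h\}$, and its period is $z^{hc}\int_\Gamma\alpha$.

We now use the deformation of $W$ to the normal bundle of $Z$, with parameter
$\epsilon$. Write $|\chi|$ for the sum of the entries of $\chi$. In this family
$\epsilon^{-|\chi_\varpi|}\varpi$, $\epsilon^{-|\chi_f|}f$ and
$\epsilon^{-|\chi_\omega|}\omega$ specialize to $\varpi_0$, $f_0$ and $\omega_0$. The
map $(\varpi_0,f_0)$ is a submersion on $P$. So for small $\epsilon>0$ the compact
family of cycles $\rho(z)\Gamma$, with $1\leq|z|\leq2$, deforms to a continuous family
of cycles
$$\Gamma_z\subset\{\varpi=\epsilon^{|\chi_\varpi|},\ f=\epsilon^{|\chi_f|}z^h\},$$
as close to $o$ as we wish. The period of $\omega/(\dlog\varpi\wedge\dlog f)$ over
$\Gamma_z$ is $\epsilon^{|\chi_\omega|}(z^{hc}\int_\Gamma\alpha+o(1))$, uniformly in
$z$.

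Fix a small $\epsilon$, and choose $|z|$ so that the corresponding circle of values of
$f$ misses the finitely many critical values. The class of
$\sum_{\eta^h=1}\eta^{-hc}\,\Gamma_{\eta z}$ is nonzero, since its period is nonzero.
The monodromy along the circle replaces $z$ by $\exp(2\pi\sqrt{-1}/h)z$, so it
multiplies this class by $\exp(2\pi\sqrt{-1}\,c)$.
\end{proof}

\section{A Product--Sum Inequality and the Upper Bounds}

Let $\fa\subset\cO$ be an $\fm$-primary ideal, and let $r\leq N$ be an integer with
$A:=\lct(\fa)\leq r$. Put $n=N-r$ and $\delta=r-A$.

On a log resolution of $\fa\fm$, let $s$ be the largest value of
$\ord_E\fm/\ord_E\fa$ among the divisors computing $\lct(\fa)$. For small rational
$\mu>0$, put $\lambda=A-s\mu$. Then the pair $\fa^\lambda\fm^\mu$ is lc but not klt,
and all its lc places compute $\lct(\fa)$. We take $\mu$ so small that
$\lambda>\max(0,A-1/4)$. We fix an lc place $v$ which is a Koll\'ar component,
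normalized by $v(\fa)=1$. Thus $A(v)=A$ and $\lambda<r$.

We order the coordinates greedily: given $y_1,\dots,y_{k-1}$, we choose $y_k$ so as to
minimize $v(dy_1\wedge\dots\wedge dy_k)$. Define numbers $e_l$ by
$$v(dy_1\wedge\dots\wedge dy_k)=e_1+\dots+e_k.$$
Gaussian elimination over $\cO_v$ shows that $e_1\leq\dots\leq e_N$. It also gives a
basis $\alpha_1,\dots,\alpha_N$ of $M_v$ and elements $g_l$ with $v(g_l)=e_l$ such
that, for every $k$, the forms $dy_1,\dots,dy_k$ and
$g_1\alpha_1,\dots,g_k\alpha_k$ span the same $\cO_v$-module.

\begin{lemma}\label{weights}
We have $\sum e_l=A$, $\ e_1=v(\fm)$, $\ e_l\leq b_l$ for all $l$, and $e_N\leq1$.
\end{lemma}

\begin{proof}
The first two assertions are clear, as $v(dy_l)=v(y_l)$. If $g\in\cO$ and $v(g)<e_l$,
then the reduction of $\dlog g$ modulo the maximal ideal of $\cO_v$ lies in the span of
$\alpha_1,\dots,\alpha_{l-1}$. Hence no $l$ such elements have algebraically
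independent initial forms, and $e_l\leq b_l$.

Write $v=\ord_E/h$, where $h=\ord_E\fa$. Every component of the set of arcs of order
$\geq h$ along $\fa$ has codimension at least $hA=A(E)$. So $Z_E$ is one of these
components. It is therefore stable under the connected group of translations
$y_l(t)\mapsto y_l(t)+\xi t^h$, where $\xi\in\CC$. Evaluate $g\in\cO$ on the translates
of a general arc of $Z_E$, and take the term linear in $\xi$. This gives
$v(\partial g/\partial y_l)\geq v(g)-1$. So the coefficients of every element of $M_v$
in the basis $dy_1,\dots,dy_N$ have value at least $-1$, which means that $e_N\leq1$.
\end{proof}

Put $S_k=\delta+e_1+\dots+e_k$. By the lemma, $S_{n+1}\geq r-(r-1)=1$. It is essential
that the constants in the next statement depend only on $n-k$.

\begin{proposition}\label{productsum}
Let $1\leq k\leq n$ and $i=n-k$, and suppose that $e_{k+1}\geq4(i+1)S_k$. Then there
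is a positive integer $q$ such that
$$\frac1q\leq2(i+1)S_k\qquad\text{and}\qquad
\varphi(q)\leq\frac{2^{O((i+1)^3)}}{e_{k+1}\cdots e_n}.$$
\end{proposition}

\begin{proof}
Put $\theta=e_1+\dots+e_k$ and $j=N-k=r+i$. The hypothesis gives
$\delta+\theta\leq1/4$, so that $\lambda>r-1/2$. We extend $v$ to an algebraic closure
of $K$. We will construct a ring $\cO'$ of dimension at most $2i+2$ to which
Propositions~\ref{growth} and \ref{monodromy} apply.

\smallskip

\emph{Step 1: making the first $k$ coordinates constant.}
Let $K_0=\CC(y_1,\dots,y_k)$ and $l>k$. The restrictions of $v$ to $K_0$ and to
$K_0(y_l)$ are divisorial, so their graded rings have transcendence degrees $k$ and
$k+1$. Factoring polynomials in $y_l$ into linear factors, we find
$c_l\in\overline{K_0}$ such that $\ini(y_l-c_l)$ is transcendental over
$\gr_v\overline{K_0}$. Then
$$\theta+v(y_l-c_l)=v(dy_1\wedge\dots\wedge dy_k\wedge dy_l)\geq\theta+e_{k+1}.$$

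Take a finite extension of $K_0$ which contains all the $c_l$ and whose value group
contains $1$ and $\theta$. Let $\Lambda$ be its valuation ring and $\varpi$ a
uniformizer. We write $\varpi_a$ for the power of $\varpi$ of value $a$. Put
$$z_l=(y_{k+l}-c_{k+l})/\varpi_\theta\quad(1\leq l\leq j),\qquad
\cO_1=\Lambda[z_1,\dots,z_j]_{(\varpi,z)}.$$
We have $v(z_l)\geq e_{k+1}-\theta>0$, so $v$ dominates $\cO_1$. This ring contains
$\cO$. The ideal $\fm\cO_1=y_1\cO_1$ is generated by a power of $\varpi$. Up to a unit,
the Jacobian $J_1$ of $\cO_1$ over $\cO$ is also a power of $\varpi$, and
$v(\varpi J_1)=(j+1)\theta$.

\smallskip

\emph{Step 2: most equations become linear.}
Let $f$ lie in the $\CC$-span of a fixed finite set of polynomial generators of $\fa$.
Its constant term as a polynomial in $z$ has value at least
$\min(1,e_{k+1})\geq2\theta$. Therefore
$$f=\varpi_\theta L_f(z)+\varpi_{2\theta}Q_f(z),$$
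where $Q_f\in\Lambda[z]$, and $L_f$ is a linear form over $\Lambda$ which depends
linearly on $f$. After a linear change of the $z_l$ over $\Lambda$, we may assume that
the $L_f$ generate the module $\bigoplus\Lambda\varpi_{t_l}z_l$, where
$0\leq t_1\leq\dots\leq t_j\leq\infty$.

Let $p_0$ be the number of $l$ with $t_l<\theta$. Let $w$ be the monomial extension of
$v|_\Lambda$ with $w(z_l)=\theta$ for $l\leq p_0$ and $w(z_l)=0$ otherwise. Then
$w(dy)=(j+1+p_0)\theta$ and $w(\fa)\geq2\theta$. Hence $j+1+p_0\geq2A>2r-1$, that is,
$p_0\geq r-i-1$. We put
$$p=\max(0,r-i-1),\qquad d=j-p,\qquad r'=r-p.$$
Thus $p\leq p_0$, $\ i+1\leq d\leq2i+1$, and $1\leq r'\leq i+1$.

Choose general $f_1,\dots,f_p$ in the above span. Let $U_{ml}\varpi_{t_l}$ be the
coefficient of $z_l$ in $L_{f_m}$. Then $U=(U_{ml})_{m,l\leq p}$ is invertible over
$\Lambda$. Define $u_1,\dots,u_p$ by
$$f_m=\varpi_1\sum_{l\leq p}U_{ml}u_l.$$
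We have $v(u_l)\geq0$. We claim that the residues of the $u_l$ are algebraically
independent over the residue field of $\Lambda$.

For $\xi\in\CC^p$, let $\tau_\xi$ be the $\Lambda$-automorphism of $\cO_1$ which adds
$\xi_l\varpi_{1-\theta-t_l}$ to $z_l$ for $l\leq p$ and fixes the other $z_l$. Since
$t_p<\theta$, it changes each generator of $\fa$ by an element of $\varpi_1\cO_1$, and
$\tau_\xi(u_l)\in u_l+\xi_l+\varpi\cO_1$. So $\tau_\xi$ preserves the lc pair
$(\fa,\varpi_1)^AJ_1^{-1}$, of which $v$ is an lc place. There are only countably many
lc places. Hence the stabilizer of $v$ has countable index in $\CC^p$, and it is
Zariski dense. Any polynomial relation among the residues of the $u_l$ remains valid
after translation by this stabilizer. It must therefore be zero, which proves the
claim.

\smallskip

\emph{Step 3: making the linear equations constant.}
For $l\leq p$, the element $\varpi_{1-\theta-t_l}u_l$ lies in $\cO_1$, and it is
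congruent to $z_l$ modulo $(\varpi,z_{p+1},\dots,z_j)$. So these elements can replace
$z_1,\dots,z_p$ in a regular system of parameters. Let $\cO'$ be the localization of
$\cO_1[u_1,\dots,u_p]$ at the center of $v$. By the claim, $\cO'$ is regular of
dimension $d+1$, with parameters $\varpi,z_{p+1},\dots,z_j$.

In $\cO'$, the product $F=f_1\cdots f_p$ is a unit times $\varpi_1^p$. The Jacobian $J$
of $\cO'$ over $\cO$ is a unit times $J_1\prod_{l\leq p}\varpi_{1-\theta-t_l}$.
Therefore
$$\zeta:=v(\varpi J/F)=(d+1)\theta-\sum_{l\leq p}t_l\leq2(i+1)\theta,$$
and
\begin{equation}\label{discrepancy}
A_{\cO'}(v)-v(\varpi)=A-p-\zeta=r'-\delta-\zeta.
\end{equation}
By Bertini's theorem on a log resolution, the pair $(F)\fa^{\lambda-p}\fm^\mu$ is lc,
and $v$ is an lc place of it. By Lemma~\ref{kollar}\,iii), the triple
$(\cO',F,\varpi)$ is as in Section~2.

\smallskip

\emph{Step 4: the colength.}
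Let $\fa'_T$, $\ell'$ and $b'_l$ refer to $\cO'$. We have $b'_1=v(\varpi)\leq\theta$.
We claim that
$$b'_{l+1}\geq e_{k+l}-\theta\geq e_{k+l}/2\qquad(1\leq l\leq d).$$
Indeed, the logarithmic differentials of the elements of $\Lambda$ span the same module
as $\alpha_1,\dots,\alpha_k$. Together with the $du_m$, they span a direct summand of
$M_v$ of rank $k+p$. Modulo this summand, the differential of any $g\in\cO'$ is an
$\cO_v$-combination of the $dz_m$, hence of the forms
$g_{k+m}\alpha_{k+m}/\varpi_\theta$. So if $v(g)<e_{k+l}-\theta$, the reduction of
$\dlog g$ lies in a fixed subspace of dimension at most $k+p+l-1$. The residue field of
$\cO'$ has transcendence degree $k+p-1$, and the claim follows.

Put $S=2(i+1)\theta$. Then $\zeta\leq S$ and $b'_1\leq S\leq e_{k+1}-\theta$. In
particular $\fa'_S=(\varpi_S,z_{p+1},\dots,z_j)$, so that $\ell'(S)=S/v(\varpi)$.
Applying Proposition~\ref{growth} on consecutive intervals from $S$ to $2r'$, we get
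$$\ell'(2r')\leq\Gamma_{d+1}^{d+1}\,\frac{2r'}{v(\varpi)}
\prod_{l=1}^d\frac{4r'}{e_{k+l}}.$$
The colength of $(\fa'_T,\varpi)$ equals $\ell'(T)-\ell'(T-v(\varpi))$, and it is
nondecreasing in $T$. So the ideal $\fb=\fa'_{r'}$ satisfies
$$\length\big(\cO'/(\fb,\varpi)\big)\leq\frac{v(\varpi)}{r'}\,\ell'(2r')
\leq\frac{2^{O((i+1)^3)}}{e_{k+1}\cdots e_n}.$$
For the last inequality we used that $e_l\geq1/(i+2)$ for $l>n$. This holds because
$1\leq S_{n+1}\leq S_k+(i+1)e_{n+1}\leq(i+2)e_{n+1}$.

\smallskip

\emph{Step 5: conclusion.}
We have $\fa^{r'}\cO'\subseteq\fb$ and $v(\fb)=r'$. Pulling back the pair
$(F)\fa^{\lambda-p}\fm^\mu$, we obtain hypothesis i) of Proposition~\ref{monodromy},
with the exponent $(\lambda-p)/r'\in(0,1)$. Hypothesis ii) follows by pulling back the
pair of Lemma~\ref{kollar}\,ii). By (\ref{discrepancy}), we get a rational number $c$
with $1-(\delta+\zeta)/r'\leq c<1$. Its denominator $q$ satisfies
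$$1/q\leq1-c\leq\delta+\zeta\leq2(i+1)S_k,$$
and Step 4 gives the bound on $\varphi(q)$.
\end{proof}

\begin{corollary}\label{recursion}
We have $\prod_{k=1}^N(1/S_k)\leq2^{O(2^n)}$.
\end{corollary}

\begin{proof}
The factors with $k>n$ are at most $1$. For $0\leq i<n$, put
$G_i=\max(0,-\log_2S_{n-i})$ and $H_i=G_0+\dots+G_i$. Put also $G_{-1}=H_{-1}=0$. Let
$k=n-i$.

If $e_{k+1}<4(i+1)S_k$, then $S_{k+1}\leq(4i+5)S_k$, and so
$G_i\leq G_{i-1}+O(i+1)$.

Otherwise, $S_l\leq(i+2)e_l$ for $k<l\leq n$. So the integer $q$ of
Proposition~\ref{productsum} satisfies
$$L:=\log_2\varphi(q)\leq H_{i-1}+O((i+1)^3).$$
The elementary bounds $q\leq\varphi(q)(1+\log_2q)$ and $q\leq2\varphi(q)^2$ give
$$\log_2q\leq L+\log_2(2L+2)\leq\big(1+(i+1)^{-2}\big)L+O(i+1).$$
Moreover, $G_i\leq\log_2q+O(i+1)$.

In both cases we get
$$H_i\leq\big(2+(i+1)^{-2}\big)H_{i-1}+O((i+1)^3).$$
Since $\prod(1+(i+1)^{-2})$ and $\sum(i+1)^32^{-i}$ converge, it follows that
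$H_i=O(2^i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{valuative}]
If the center of $E$ has codimension less than $r$, we take for $E'$ the divisor
obtained by blowing up its generic point. Otherwise, we localize at this generic point
and extend scalars as in the proof of Proposition~\ref{monodromy}. This can only
decrease $N$, and it makes the center a closed point. Adding to $\fa$ a high power of
the maximal ideal and using \'etale coordinates, we may assume that $\fa\subset\cO$ is
$\fm$-primary. It has $\lct(\fa)\leq r$, or $\lct(\fa)<r$ in the strict case. We may
also enlarge $\fa$, so we assume that it is maximal among the $\fm$-primary ideals with
this property.

Let $v$ be as at the beginning of this section. By maximality,
$\fa=\{g\mid v(g)\geq1\}$. If $\delta>0$, let $h=\lfloor N/\delta\rfloor+1$, so that
$h\leq2N/\delta$. Then $\lct(\fa+\fm^h)\leq A+N/h<r$. Maximality gives
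$\fm^h\subseteq\fa$, and therefore $he_1\geq1$.

In all cases we thus have $\delta\leq2Ne_1$, and so $S_l\leq3Ne_l\leq3Nb_l$ for all
$l$. Corollary~\ref{recursion} gives
$$1/\textstyle\prod b_l\leq(3N)^N2^{O(2^{N-r})}.$$
Let $E'$ be the divisor given by Proposition~\ref{index}. It satisfies
$A(E')=\lct(\fa)\ord_{E'}\fa$, so it has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general} and of the upper bound in
Theorem~\ref{main}]
We first show that if (\ref{crit}) holds for some $m$, then it holds for some
$m\leq2^{C2^n}$. Choose a component of $\pi_m^{-1}(X_{\rm sing})$ of dimension at least
$(m+1)n$, and a closed point $x$ in its image. Let $N=\dim T_xX$. If $N\geq2n$, then
(\ref{crit}) holds for $m=1$.

Otherwise, we shrink $X$ around $x$ and embed it in a smooth variety $Y$ of dimension
$N$, with ideal $\fa$ and codimension $r=N-n\geq1$. Our component defines a cylinder of
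codimension at most $r(m+1)$ in the arc space of $Y$. This gives an integer-valued
valuation $w$, centered in $X_{\rm sing}$, with
\begin{equation}\label{witness}
A(w)\leq r(m+1),\qquad w(\fa)\geq m+1.
\end{equation}
By Theorem~\ref{valuative}, there is a divisor $E'$ centered in $X_{\rm sing}$ with
$A(E')\leq r\ord_{E'}\fa$ and $A(E')\leq2^{C2^n}$. Here we used that $N\leq2n$.

Let $h=\lceil A(E')/r\rceil$, so that $h\leq\ord_{E'}\fa$. The image of $Z_{E'}$ in
$Y_{h-1}$ lies in $\pi_{h-1}^{-1}(X_{\rm sing})$, and it has dimension at least
$hN-A(E')\geq hn$. Thus (\ref{crit}) holds for $m=h-1$.

Consequently, if $X_m$ is irreducible for all $m\leq M$, then (\ref{crit}) fails for
every $m$. This says that $X$ is Mather--Jacobian canonical \cite{dFD}. Such varieties
are normal and have rational singularities \cite{dFD}, \cite{EIM}, which proves
Theorem~\ref{general}\,i).

If $X$ is l.c.i., then the irreducibility of one $X_m$ with $m\geq M$ implies that of
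all lower jet schemes. So $X$ has rational singularities. The converse is
\cite[Theorem 0.1]{Mu}.

For Theorem~\ref{general}\,ii), we start from a component of $X_m$ of dimension greater
than $(m+1)n$ and argue in the same way. If $N>2n$, then $\dim X_1>2n$. Otherwise we
use the strict case of Theorem~\ref{valuative}, with $h=\lfloor A(E')/r\rfloor+1$.
\end{proof}

\section{Examples and Open Problems}

Let $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$ be Sylvester's sequence. For $n\geq2$, put
$$d_n=(s_n-1)(2s_n-3).$$
Thus $d_2=6$, $d_3=66$ and $d_4=3486$. Since $s_n-1\geq2^{2^{n-2}}$, we have
$d_n-1\geq(s_n-1)^2\geq2^{2^{n-1}}$. The following example therefore completes the
proof of Theorem~\ref{main}. Its weights are familiar from the constructions of
Calabi--Yau and Fano varieties of large index in \cite{ETW} and \cite{Wa}.

\begin{example}\label{example}
Let $y=s_n-1$, and let $X\subset\AA^{n+1}$ be defined by
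$$f=x_1^{s_1}+\dots+x_{n-1}^{s_{n-1}}+x_n^{2y-1}+x_nx_{n+1}^{2y}.$$
We show that $X_m$ is irreducible if and only if $m<d_n-1$.

The polynomial $f$ has an isolated singularity. It is homogeneous of degree $d_n$ for
the weights
$$(a_1,\dots,a_{n+1})=(d_n/s_1,\dots,d_n/s_{n-1},\,y,\,y-1),$$
which are coprime and have sum $d_n$. The jets of order $d_n-1$ with
$\ord x_i\geq a_i$ for all $i$ lie on $X$, and they form a set of dimension $nd_n$.
Hence $X_m$ is reducible for $m\geq d_n-1$, and the singularity is not rational.

Conversely, suppose that $X_m$ is reducible. By (\ref{witness}), there is an
integer-valued valuation $w$ centered at the origin with $A(w)\leq m+1\leq w(f)$. Let
$t=\min w(x_i)/a_i$, and suppose that the minimum is attained at $i=l$. Adjoin
$z=x_l^{1/a_l}$, and write $x_i=z^{a_i}x_i'$ for $i\neq l$. Then $f=z^{d_n}f'$, where
$f'(x')$ defines a smooth hypersurface, and the Jacobian is a constant times
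$z^{d_n-1}$.

So $A(w)-w(f)$ is the log discrepancy of $w$ for the normal crossing divisor $zf'=0$.
It must therefore be zero, and $w$ is centered at the generic point of a stratum. The
$x_i'$ are units there, as no component of $\{f=0\}$ is a coordinate hyperplane. Thus
$w(x_i)=ta_i$ for all $i$, and $t$ is a positive integer. We conclude that
$m+1\geq A(w)\geq\sum w(x_i)\geq d_n$.
\end{example}

\begin{conjecture}\label{exact}
For every $n\geq2$, we have $m(n)=d_n-1$.
\end{conjecture}

The example gives $m(n)\geq d_n-1$. For $n=2$, equality holds by
\cite[Remark 4.5]{Mu}. Our method does not give the reverse inequality, because of the
constants lost in Propositions~\ref{index} and \ref{productsum}. We can prove it when
weights detect the failure of rationality, as they do for quasi-homogeneous isolated
hypersurface singularities. We use a theorem of H.~Liu \cite[Theorem 1.2]{Li}: a
well-formed weighted projective space of dimension $n$ with canonical singularities has
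Fano index, that is, sum of weights, at most $d_n$.

\begin{proposition}
Let $X=\{f=0\}\subset\AA^{n+1}$ be a variety, with $n\geq2$. Suppose that there are
positive integer weights $a_1,\dots,a_{n+1}$ such that every monomial of $f$ has weight
at least $\sum a_i$. Then $X_m$ is reducible for all $m\geq d_n-1$.
\end{proposition}

\begin{proof}
Choose such weights $a$ with $d=\sum a_i$ minimal. They are coprime. The origin is a
singular point, and $X_{d-1}$ is reducible as in Example~\ref{example}. So it is enough
to show that $d\leq d_n$.

Let $P$ be the simplex spanned by the images of the standard basis vectors in
$\ZZ^{n+1}/\ZZ a$. An interior lattice point of $P$ has an integral representative
$a'=\beta+ta$, with all $\beta_i>0$, $\sum\beta_i=1$ and $0\leq t<1$. The integer
$d'=\sum a_i'=1+td$ is at most $d$. Every monomial of $f$ has $a'$-weight greater than
$td=d'-1$, hence at least $d'$. By minimality, $d'=d$. The entries of
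$a'-a=\beta-a/d$ are then integers of absolute value less than $1$, so $a'=a$.

Thus the origin is the only interior lattice point of $P$. In particular, the vertices
of $P$ are primitive. It follows that $\PP(a_1,\dots,a_{n+1})$ is well formed and has
canonical singularities, and Liu's theorem gives $d\leq d_n$.
\end{proof}

\end{document}
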